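\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\def\BC{{\mathbb C}}
\def\BF{{\mathbb F}}
\def\BR{{\mathbb R}}
\def\BZ{{\mathbb Z}}
\def\CA{{\mathcal A}}
\def\CO{{\mathcal O}}
\def\CY{{\mathcal Y}}
\def\vac{{\mathbf 1}}
\def\Vir{{\rm Vir}}
\def\wt{\operatorname{wt}}

\title{Unitary Vertex Operator Algebras of Central Charge One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the unitary vertex operator algebras of central charge $1$. No rationality, finite
generation or energy bound is assumed. The proof combines the reduction of an operator product
modulo a prime with a growth estimate for primary fields. It also yields Xu's spectrum condition
for conformal nets of central charge $1$ with finite dimensional energy eigenspaces.
\end{abstract}

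\section{Introduction}

Unitary chiral conformal field theories of central charge $c<1$ are classified \cite{KL}. They are
finite extensions of the Virasoro algebra, which has only finitely many irreducible unitary
representations at each such $c$. At $c=1$ there is a continuum of representations, and a theory
may contain infinitely many of them.

The known theories with $c=1$ are the rank one lattice algebras $V_{\BZ\alpha}$, their
$\BZ_2$-orbifolds $V_{\BZ\alpha}^+$, and the algebras of invariants $V_{A_1}^G$, where
$G\subset SO(3)$ is a closed subgroup. This list, which goes back to Ginsparg \cite{Gin}, has long
been expected to be complete. Carpi, Gaudio and Hillier \cite{CGH} showed that it exhausts the
unitary subalgebras of rank one lattice algebras. Completeness has also been established under
two other kinds of hypotheses.

The first is rationality. Kiritsis \cite{Kir} used the Serre--Stark theorem to restrict the
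partition functions, and Dong and Jiang characterized individual members of the list, see
\cite{DJ} and its sequels. Recently Gannon and Rayhaun \cite{GR} proved the classification in the
rational case. They ask for a theorem in which rationality is dropped \cite[Section~5]{GR}.

The second concerns the weights of primary fields. A Verma module with $c=1$ and integral lowest
weight is reducible precisely when the weight is a perfect square. For conformal nets, Carpi
\cite{Car} treated the case where all primary weights are squares. Xu \cite{Xu} obtained the whole
list from his \emph{spectrum condition}: a theory larger than the Virasoro algebra has a primary
field whose weight is a non-zero square. The open problem has been to exclude theories that
violate this condition. Nothing is known in advance about the generators of such a theory or about
its character.

The main result of this paper, Theorem~5.1.1, is that \emph{every unitary vertex operator algebra
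of central charge $1$ is on the list}. Most of the work goes into showing that a primary field of
non-square weight forces the existence of a primary field of weight $4$. This follows from two
statements.

The first, Proposition~3.1.1, is arithmetic. If $W$ is primary of weight $h$ and there is no
primary field of weight $4$, then the operator product of $W$ with itself contains a primary field
of weight $p+1$ for every large prime $p$ modulo which $h$ is not a square. The reason is that $1$
is congruent modulo $p$ to the central charge of the $(2,p+2)$ minimal model.

The second, Proposition~4.1.1, is analytic. Unitarity and locality force the matrix coefficients
of any field between vectors of level $N$ in the Verma module generated by $W$ to be
$e^{o(\sqrt N)}$. An explicit formula then shows that $W$ cannot couple to a primary field of
weight $n$ when $\sqrt h$ and $\sqrt n$ are both close to $1/2$ modulo $1$. Since the square roots
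of primes are equidistributed modulo $1$, the two statements together rule out the absence of
weight $4$.

Several ingredients come from elsewhere. The explicit formula, Lemma~4.2.1, is the $c=1$ case of
the factorization theorem of Alba, Fateev, Litvinov and Tarnopolsky \cite{AFLT}, see also
\cite{BB,GM}; we include a short proof in the form that we need. Estimating a primary field
through its commutators with itself and with the Virasoro algebra is a familiar device in the
study of energy bounds \cite{CKLW,CTW}. Sections~5.2.2 and 5.2.3 are vertex algebra counterparts
of the results of Carpi and Xu, and the first of them is close in spirit to \cite{McR}.

Section~2 fixes notation. The two propositions are proved in Sections~3 and~4, which are
independent of each other. Section~5 contains the classification, and Section~6 its consequence
for conformal nets.

\section{Unitary vertex operator algebras}

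\paragraph{2.1. Conventions.}
A vertex operator algebra $V=\oplus_{n\geq0}V_n$ will always have $V_0=\BC\vac$ and
$\dim V_n<\infty$. For $u\in V_\Delta$ we write $\wt u=\Delta$ and
$Y(u,z)=\sum u_{(n)}z^{-n-1}=\sum u_nz^{-n-\Delta}$, so that
\begin{equation}\label{comm}
[u_m,v_n]=\sum_{j\geq0}\binom{m+\Delta-1}{j}(u_{(j)}v)_{m+n}.
\end{equation}
A non-zero homogeneous vector of a Virasoro module is \emph{primary} if it is killed by all $L_k$,
$k>0$. If $u\in V_\Delta$ is primary, then
\begin{equation}\label{prim}
[L_k,u_m]=((\Delta-1)k-m)u_{m+k}.
\end{equation}
We denote by $M(n)$ and $L(n)$ the Verma module and the simple module of central charge $1$ and
lowest weight $n$. The \emph{level} of a vector is its weight minus $n$.

\paragraph{Definition 2.2.}
$V$ is \emph{unitary} if it is the complexification of a real vertex operator algebra $V_\BR$ that
has a positive definite invariant bilinear form with $(\vac,\vac)=1$.

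\medskip

This is equivalent to the definition by means of a Hermitian form and an antilinear involution
\cite[Chapter~5]{CKLW}. We extend the form bilinearly to $V$. The adjoint of $L_k$ is $L_{-k}$,
and if $u\in V_\Delta$ is primary, then the adjoint of $u_m$ is $(-1)^\Delta u_{-m}$.

A unitary $V$ is simple. If $c=1$, it is an orthogonal sum of modules $L(n)$ generated by primary
vectors of $V_\BR$, and the span of the primary vectors is the orthogonal complement of
$\sum_{k>0}L_{-k}V$.

Let $W$ and $U$ be primary of weights $h$ and $n$. By skew-symmetry, $W_{n-h}U\equiv\pm U_0W$ and
$W_{h-n}W\equiv(-1)^nW_{h-n}W$ modulo $L_{-1}V$. Hence
\begin{equation}\label{three}
(U,W_{h-n}W)=\pm(W,U_0W),\qquad\text{and both sides vanish if $n$ is odd.}
\end{equation}

\paragraph{Example 2.3.}
Let $\pi_\lambda$, $\lambda\in\BR$, be the Fock module for the relations
$[b_m,b_n]=m\delta_{m+n,0}$ on which $b_0=\lambda$. Its lowest vector $e^\lambda$ has weight
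$\lambda^2/2$. The Heisenberg algebra $\pi_0$ and the lattice algebras
\[
V_{\BZ\alpha}=\bigoplus_{\lambda\in\BZ\alpha}\pi_\lambda,\qquad\alpha^2\in2\BZ_{>0},
\]
are unitary with $c=1$. So are the subalgebras $\pi_0^+$ and $V_{\BZ\alpha}^+$ fixed by the
involution $\theta:b_n\mapsto-b_n$, $e^\lambda\mapsto e^{-\lambda}$.

\paragraph{Example 2.4.}
For $\alpha^2=2$ we write $V_{A_1}$ for $V_{\BZ\alpha}$. The group $K=PSL_2(\BC)$ acts on it, and
by \cite{DG}
\begin{equation}\label{DG}
V_{A_1}=\bigoplus_{j\geq0}R_j\otimes L(j^2),
\end{equation}
where $R_j$ is the simple $K$-module of dimension $2j+1$. For each closed subgroup
$G\subset SO(3)\subset K$ the algebra $V_{A_1}^G$ is unitary. The groups $SO(3)$, $O(2)$, $SO(2)$
give $L(0)$, $\pi_0^+$, $\pi_0$. Finite cyclic and dihedral groups give algebras of the form
$V_{\BZ\alpha}$ and $V_{\BZ\alpha}^+$. The tetrahedral, octahedral and icosahedral groups give
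three further examples.

\section{Operator products modulo a prime}

\paragraph{3.1. Set-up.}
In this section $V$ is unitary with $c=1$, and $W\in V_\BR$ is a primary vector of weight $h$ with
$(W,W)=1$.

\paragraph{Proposition 3.1.1.}
{\it Suppose that $V$ has no primary vector of weight $4$. Then for all but finitely many primes
$p$ such that $h$ is not a square modulo $p$, there is a primary vector $U\in V_\BR$ of weight
$p+1$ with $(W,U_0W)\neq0$.}

\medskip

We need two lemmas on the Virasoro algebra in positive characteristic. In both of them $p\geq11$
and $\BF$ is a field of characteristic $p$. Modules over $\BF$ are graded by integral weights, and
$L_0$ acts by the weight modulo $p$.

\paragraph{3.2. The vacuum module.}
Let $\Vir_c(R)$ be the vacuum module of central charge $c$ over a ring $R\ni1/2$. It has the basis
$L_{-n_1}\cdots L_{-n_d}\vac$, $n_1\geq\cdots\geq n_d\geq2$. We recall the following facts, see
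\cite{Wang}.

The module $\Vir_c(\BC)$ is simple unless $c=c_{r,s}=1-6(r-s)^2/rs$ with $r>s\geq2$ coprime. In
that case its maximal submodule is generated by a primary vector of weight $(r-1)(s-1)$. In
particular, $\Vir_1(\BC)=L(0)$.

The image of a vector $v$ in the Zhu algebra $\BC[x]$ is the polynomial $f_v$ determined,
independently of $c$, by
\begin{equation}\label{zhu}
f_\vac=1,\qquad f_{L_{-k}v}=(-1)^k\big((k-1)x+\wt v\big)f_v,\quad k\geq2.
\end{equation}
Let $\chi$ be the primary vector of weight $p+1$ at $c=c_{p+2,2}$, and let $\kappa$ be its
coefficient at $L_{-2}^{(p+1)/2}\vac$. Then
\begin{equation}\label{roots}
f_\chi=\kappa\prod_{j=1}^{(p+1)/2}(x-h_j),\qquad h_j=\frac{(p+2-2j)^2-p^2}{8(p+2)}.
\end{equation}

We scale $\chi$ so that its coefficients lie in $\BZ_{(p)}$ and are not all divisible by $p$.
Since $c_{p+2,2}\equiv1\bmod p$, it reduces to a primary vector of $\Vir_1(\BF)$.

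\paragraph{Lemma 3.2.1.}
{\it
\begin{enumerate}\itemsep=0pt
\item[$(a)$] The radical of the invariant form on $\Vir_1(\BF)_{p+1}$ is spanned by $\chi$.
\item[$(b)$] If the integer $h$ is not a square modulo $p$, then $f_\chi(h)$ is a unit of
$\BZ_{(p)}$.
\end{enumerate}}

\begin{proof}
We first show that if $v\in\Vir_1(\BF)$ is primary of weight $N$, $0<N\leq p+1$, then $N$ is even
and the coefficient of $v$ at $L_{-2}^{N/2}\vac$ is non-zero.

Filter by the number of factors. The graded object is $\BF[x_2,x_3,\dots]$, where $x_n$ is the
symbol of $L_{-n}$. For $k>0$, $L_k$ acts on it as the derivation $x_n\mapsto(n+k)x_{n-k}$, with
$x_j=0$ for $j<2$. Let $\xi$ be the symbol of $v$, and let $x_n$ be the variable of largest index
in $\xi$. If $n\geq3$, then
\[
0=L_{n-2}\xi=(2n-2)x_2\,\partial\xi/\partial x_n.
\]
As $\deg\xi<p$, this forces $n=p+1$. Then $\xi$ is proportional to $x_{p+1}$, which is not killed
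by $L_1$. Hence $\xi$ is a multiple of a power of $x_2$, as claimed.

In particular, $\kappa$ is a unit. Since $h_j\equiv(j-1)^2/4\bmod p$, item $(b)$ follows from
\eqref{roots}. It also follows that the primary vectors of weight $p+1$ are proportional to
$\chi$.

A vector of least weight in the radical is primary, hence of even weight. To prove $(a)$ it is
therefore enough to check that the Gram determinant $D_N(c)$ of $\Vir_c$ in weight $N\leq p-1$ is
a $p$-adic unit at $c=1$.

The leading coefficient of the polynomial $D_N$ comes from the diagonal of the Gram matrix. It is
the product, over the basis vectors $\prod L_{-n}^{m_n}\vac$, of the numbers
$\prod m_n!\,((n^3-n)/12)^{m_n}$. Its $p$-adic valuation is $0$ if $N<p-1$, and $1$ if $N=p-1$.
The roots of $D_N$ are numbers $c_{r,s}$ with $(r-1)(s-1)\leq N$. For these $0<r-s<p$, so
$1-c_{r,s}$ has valuation $\leq0$. If $N=p-1$, then $c_{p,2}$ is a root, and $1-c_{p,2}$ has
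valuation $-1$. Thus $D_N(1)$ has valuation $\leq0$. Being $p$-integral, it is a unit.
\end{proof}

\paragraph{3.3. Verma modules.}
Let $M_\BF(n)$ and $L_\BF(n)$ be the Verma module and the simple graded module over $\BF$ with
$c=1$ and lowest weight $n\in\BZ$. Consider a module with finite dimensional weight spaces and
weights bounded below. The multiplicity of $L_\BF(m)$ in it is determined by its character in
weights $\leq m$.

\paragraph{Lemma 3.3.1.}
{\it If $n\geq2$ and $L_\BF(p+1)$ is a subquotient of $M_\BF(n)$, then $n\in\{4,p,p+1\}$.}

\begin{proof}
The Kac determinant for $c=1$, lowest weight $x$ and level $N$ is
\begin{equation}\label{kac}
K_N\prod_{r,s\geq1}\big(x-(r-s)^2/4\big)^{\mathsf p(N-rs)},
\end{equation}
where $\mathsf p$ counts partitions and $K_N$ is a product of powers of the numbers $(2r)^ss!$
with $rs\leq N$, see \cite{KR}. For $n\geq2$, weights $\leq p+1$ correspond to levels $N<p$, where
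$K_N$ is prime to $p$.

Deform the lowest weight to $n+t$ over $\BF[[t]]$. The resulting Jantzen filtration
$M^1\supset M^2\supset\cdots$ of $M_\BF(n)$ satisfies, in weights $\leq p+1$,
\[
\sum_{i>0}\operatorname{ch}M^i=\sum_{(r-s)^2\equiv4n\bmod p}\operatorname{ch}M_\BF(n+rs),
\]
and $M^1$ is the maximal proper graded submodule. Write $n\to n'$ if $2\leq n<n'\leq p+1$ and
$n'=n+rs$ with $(r-s)^2\equiv4n$, or equivalently $(r+s)^2\equiv4n'\bmod p$. By descending
induction on $n$, the hypothesis gives a chain $n\to\cdots\to p+1$.

Every arrow has $r+s\leq rs+1\leq p$. If $n'=p+1$, then $r+s$ is $2$ or $p-2$. The first case
gives $n=p$. In the second, $rs=p-3$ because $2(p-4)>p-1$, and so $n=4$.

If $n'=p$, then $r+s=p$ and $n\leq1$, which is excluded. If $n'=4$, then $rs\leq2$, so $4$ or $9$
is congruent to $16$ modulo $p$, which is false. Thus no arrow ends at $p$ or at $4$.
\end{proof}

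\paragraph{3.4. Proof of Proposition 3.1.1.}
Put $\psi_n=W_{h-n}W\in V_n$. Then $\psi_0=\pm\vac$, and by \eqref{prim}
\begin{equation}\label{psi}
L_k\psi_n=\big((k-1)h+n-k\big)\psi_{n-k},\qquad k>0.
\end{equation}
Comparing this with \eqref{zhu} we obtain
\begin{equation}\label{pair}
(v,\psi_n)=\pm f_v(h),\qquad v\in L(0)_n.
\end{equation}

If $n>2h$, then $W_{n-h}W=0$, and \eqref{comm} gives
\[
(\psi_n,\psi_n)=(-1)^h\sum_{j=0}^{2h-1}\binom{n-1}{j}\big(W,(W_{(j)}W)_0W\big).
\]
Hence all the numbers $(\psi_n,\psi_n)$ lie in one finitely generated subring of $\BC$. Only
finitely many primes are invertible in such a ring. Let $p\geq11$ be any other prime, with $h$ not
a square modulo $p$. By Chevalley's extension theorem, the ring is contained in a valuation ring
$\CO$ of $\BC$ whose residue field $\BF$ has characteristic $p$.

Let $\Lambda$ be the $\CO$-span of the vectors $L_{-k_1}\cdots L_{-k_d}\psi_n$ with $d\geq0$,
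$k_i>0$ and $n\leq p+1$. By \eqref{psi} it is stable under all $L_k$. By adjointness and induction
on the weight, $(\Lambda,\Lambda)\subset\CO$. The complex span of $\Lambda$ is
\[
L(0)\oplus V',\qquad V'\cong\bigoplus_{n\in S}L(n),
\]
where $S$ is the set of those $n$, $0<n\leq p+1$, for which $\psi_n$ has a non-zero primary
component. By \eqref{three} the elements of $S$ are even, and by hypothesis $4\notin S$. Again by
\eqref{three}, it suffices to prove that $p+1\in S$. Suppose that this is false.

Let $\Lambda'$ be the projection of $\Lambda$ to $V'$. Its weight components are finitely
generated and torsion free, hence free over $\CO$. Therefore $\Lambda'\otimes\BF$ has the same
character as $V'$. The character of $L(n)$ is that of a quotient of $M_\BF(n)$, namely the
reduction of the $\CO$-form generated by the lowest vector. By Lemma~3.3.1, $L_\BF(p+1)$ is not a
subquotient of $\Lambda'\otimes\BF$.

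It follows that the weight $p+1$ component of $\Lambda'\otimes\BF$ lies in the submodule generated
by the lower weights. By Nakayama's lemma, $\Lambda'_{p+1}=\sum_{k>0}L_{-k}\Lambda'_{p+1-k}$. So
there are $y_k\in\Lambda$ such that
\[
x=\psi_{p+1}-\sum_{k>0}L_{-k}y_k\ \in\ \Lambda\cap L(0)_{p+1}.
\]
Regard $\chi$, with the same coefficients, as a vector of $\Vir_1(\BZ_{(p)})\subset\Lambda$. Then
$L_k\chi\in p\Lambda$ for $k>0$, and by \eqref{pair}
\[
(\chi,x)\equiv\pm f_\chi(h)\mod p\CO.
\]
This is a unit by Lemma~3.2.1$(b)$.

Complete $\chi$ to a basis $\chi,e_2,\dots,e_d$ of $\Vir_1(\BZ_{(p)})_{p+1}$. The vectors
$x,\chi,e_2,\dots,e_d$ are linearly dependent over $\BC$, so their Gram determinant is $0$. But by
Lemma~3.2.1$(a)$ its image in $\BF$ is
\[
-(\chi,x)^2\det\big((e_i,e_j)\big)_{i,j\geq2}\neq0.
\]
This contradiction proves the proposition. \hfill$\square$

\section{Growth of matrix coefficients}

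\paragraph{4.1. Set-up.}
For real $a$ and $\sigma$ with $2\sigma\notin\BZ$, put
\begin{equation}\label{Theta}
\Theta(a,\sigma)=\cos^2\frac{\pi a}2\left(1-\frac{\sin^2(\pi a/2)}{\cos^2\pi\sigma}\right).
\end{equation}

\paragraph{Proposition 4.1.1.}
{\it Let $V$ be unitary with $c=1$, and let $W,U\in V_\BR$ be primary of weights $\sigma^2$ and
$a^2$, where $\sigma\notin\BZ$. If $(W,U_0W)\neq0$, then $|\Theta(a,\sigma)|\leq1$.}

\medskip

Note that $2\sigma\notin\BZ$ here, since $\sigma^2$ is an integer. By \eqref{kac}, $W$ generates a
copy $M\subset V_\BR$ of the real Verma module of lowest weight $\sigma^2$. We normalize
$(W,W)=1$.

There is a unique bilinear form $(x,\Phi_ay)$ on $M$ such that $(W,\Phi_aW)=1$ and, for
homogeneous $x$, $y$ and all $k$,
\begin{equation}\label{ward}
(L_{-k}x,\Phi_ay)-(x,\Phi_aL_ky)=(\wt x-\wt y+ka^2)(x,\Phi_ay).
\end{equation}
Its values on the Poincar\'e--Birkhoff--Witt basis are polynomials in $\sigma^2$ and $a^2$. By
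\eqref{prim}, every primary $u\in V$ of weight $a^2$ satisfies
\begin{equation}\label{compress}
(x,Y(u,1)y)=(W,u_0W)\,(x,\Phi_ay),\qquad x,y\in M.
\end{equation}

For a bilinear form $B$ on a graded Euclidean space, let $\|B\|_N$ be the supremum of $|B(x,y)|$
over homogeneous unit vectors of levels $\leq N$, and let
\[
\gamma(B)=\limsup_{N\to\infty}N^{-1/2}\log(1+\|B\|_N).
\]
We shall bound $\gamma(\Phi_a)$ on both sides, and then show that it vanishes if $\Phi_a$ occurs
in $V$.

\paragraph{4.2. An explicit formula.}
Identify $M$ isometrically with the real Fock space $\pi_{\sqrt2\sigma}$, with oscillators
$b_n^-$. Take a second Fock space $\pi_0$, with oscillators $b^+_n$, and on it the form given by
\[
E_a=\exp\Big(\sqrt2a\sum_{n>0}b^+_{-n}/n\Big)\exp\Big(-\sqrt2a\sum_{n>0}b^+_n/n\Big).
\]
The product $M\otimes\pi_0$ is the Fock space of the two bosons $(b^+\pm b^-)/\sqrt2$, whose
charges are $\sigma_1=\sigma$ and $\sigma_2=-\sigma$. Products of Schur functions in these bosons
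form an orthonormal basis $s_Y$. It is indexed by pairs of partitions $Y=(Y_1,Y_2)$, and $s_Y$ has
level $|Y_1|+|Y_2|$.

A \emph{hook} of $Y$ is a triple $(i,P,Q)$, where $P$ and $Q$ are the arm and the leg of a
diagonal box of $Y_i$. Put
\[
w_a(i,P,Q)=\frac1{P!\,Q!}\prod_{k=-Q}^{P}\frac{(k+a)(k+2\sigma_i+a)}{k+2\sigma_i}.
\]
Given two pairs $Y$ and $Y'$, form two lists $B^+$ and $B^-$ as follows:
\begin{itemize}\itemsep=0pt
\item a hook of $Y$ contributes $\sigma_i+a+P+\frac12$ to $B^+$ and $\sigma_i+a-Q-\frac12$ to
$B^-$;
\item a hook of $Y'$ contributes $\sigma_i-Q-\frac12$ to $B^+$ and $\sigma_i+P+\frac12$ to $B^-$.
\end{itemize}

\paragraph{Lemma 4.2.1 (cf.\ \cite{AFLT,BB,GM}).}
{\it As rational functions of $a$ and $\sigma$,}
\begin{equation}\label{cauchy}
\big(s_Y,(\Phi_a\otimes E_a)s_{Y'}\big)=\pm\prod_{\text{\rm hooks of }Y}w_a
\prod_{\text{\rm hooks of }Y'}w_{-a}\cdot
\det\Big(\frac1{\xi-\eta}\Big)_{\xi\in B^+,\,\eta\in B^-}.
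\end{equation}

\begin{proof}
Let the levels be at most $N$. By \eqref{kac}, the Verma module maps isomorphically onto the Fock
module in these levels if $2\sigma\notin\BZ$ or $|2\sigma|>N$. The left hand side is thus
polynomial in $a$ and rational in $\sigma$. It suffices to verify the equality up to sign for
integers $a>2N$ and $\sigma>a+2N$, since these form a Zariski dense set.

For such values we use the boson--fermion correspondence \cite{KR} for two charged fermions. Let
$\phi^i_k$, $i=1,2$, $k\in\BZ+\frac12$, create a particle of colour $i$ at the site $k$, and put
$\phi(z)=\sum_k(\phi^1_k+\phi^2_k)z^{k-1/2}$. The field
\[
\phi(z)\,\partial\phi(z)\cdots\partial^{2a-1}\phi(z)
\]
is a $GL_2$-translate of a multiple of the exponential field of charge $(2a,0)$. It is therefore
primary of weight $2a^2$ for the total Virasoro algebra, and primary of charge $\sqrt2a$ for
$b^+$. The same holds for its component of charge $(a,a)$.

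That component is consequently the product of the exponential field in $b^+$ of weight $a^2$ and a
Virasoro primary field in $b^-$ of weight $a^2$. At $z=1$, as a map from the sector of charge
$(\sigma_1,\sigma_2)$ to the sector of charge $(\sigma_1+a,\sigma_2+a)$, it is proportional to
$\Phi_a\otimes E_a$.

On the other hand, at $z=1$ the field equals $\sum_A\pm\delta(A)\phi_A$. Here $A$ runs over sets
of $2a$ coloured sites, $\phi_A$ is the product of the corresponding creation operators, and
$\delta(A)$ is the Vandermonde determinant of the sites. Between the lowest vectors of the two
sectors only
\[
A_0=\{\sigma_i+\tfrac12,\dots,\sigma_i+a-\tfrac12:\ i=1,2\}
\]
contributes. Between $s_{Y'}$ and $s_Y$ only $A=(A_0\setminus B^-)\cup B^+$ does. Hence the left
hand side of \eqref{cauchy} is $\pm\delta(A)/\delta(A_0)$.

Put $g(\xi)=\prod_{k\in A_0,\,k\neq\xi}(\xi-k)$. Then
\[
\frac{\delta(A)}{\delta(A_0)}=\pm\frac{\delta(B^+)\delta(B^-)}{\prod_{\xi\in B^+,\eta\in B^-}(\xi-\eta)}
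\cdot\frac{\prod_{\xi\in B^+}g(\xi)}{\prod_{\eta\in B^-}g(\eta)}.
\]
The first factor is the Cauchy determinant. Up to sign, a hook of $Y$ and a hook of $Y'$
contribute to the second factor, respectively,
\[
\frac{(P+a)!}{P!\,Q!\,(a-1-Q)!}\prod_{j=0}^{a-1}\frac{2\sigma_i+P+1+j}{2\sigma_i-Q+j},\qquad
\frac{(Q+a)!}{P!\,Q!\,(a-1-P)!}\prod_{j=0}^{a-1}\frac{2\sigma_i-Q-1-j}{2\sigma_i+P-j}.
\]
These are $\pm w_a$ and $\pm w_{-a}$.
\end{proof}

\paragraph{4.3. Two estimates.}
From now on $\sigma$ is fixed, and $C$ denotes various constants that depend only on $\sigma$.

\paragraph{Lemma 4.3.1.}
{\it $\gamma(\Phi_a)\leq C(1+|a|)$ for all real $a$.}

\begin{proof}
There are at most $e^{C\sqrt N}$ basis vectors of level $\leq N$, and $\Phi_a$ is the restriction
of $\Phi_a\otimes E_a$ to $M\otimes e^0$. So it is enough to bound \eqref{cauchy} by
$\exp(C(1+|a|)\sqrt N)$ for levels $\leq N$.

We do this for complex $a$ at distance at least $1/6$ from the set $Z=\BZ+\{0,\pm2\sigma\}$. Every
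closed interval of length $1$ in $[0,\infty)$ contains an $R$ such that the circle $|a|=R$ is at
distance at least $1/6$ from $Z$. Since \eqref{cauchy} is a polynomial in $a$, the maximum
principle then gives the bound for all $a$.

A partition with $r$ hooks has at least $r^2$ boxes, so the determinant has size at most
$4\sqrt N$. In each row the differences $\xi-\eta$ are bounded away from $0$ in terms of $\sigma$
alone. They fall into four groups, each consisting of distinct elements of one coset of $\BZ$.
Thus the rows have length at most $C$, and by Hadamard's inequality the determinant is at most
$e^{C\sqrt N}$ in absolute value.

Next,
\[
|w_a(i,P,Q)|=|a|\,\Big|1+\frac a{2\sigma_i}\Big|\prod_{x\in\{0,2\sigma_i\}}\
\prod_{-Q\leq k\leq P,\ k\neq0}\Big|1+\frac a{k+x}\Big|,
\]
and $|k+x|\geq|k|/C$ in this product. Let $m=\min(P,Q)+1$ and $m'=\max(P,Q)+1$. For $0<k<m$ the
factors with indices $\pm k$ multiply to
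\[
\Big|1+\frac{a^2+2ax}{x^2-k^2}\Big|\leq1+\frac{C(1+|a|)^2}{k^2},
\]
and $\prod_{k\geq1}(1+t^2/k^2)\leq e^{\pi t}$ for $t\geq0$. The remaining indices have
$m\leq|k|<m'$, and their factors are at most $1+C|a|/|k|$. Therefore
\[
\log|w_{\pm a}(i,P,Q)|\leq C(1+|a|)\big(1+\log(m'/m)\big).
\]

Consider the $r$ hooks of one partition of size $\leq N$. The numbers $m$ are distinct positive
integers, and the numbers $m'$ add up to at most $N$. So
\[
\prod\frac{m'}m\leq\frac{(N/r)^r}{r!}\leq\frac{N^r}{(r!)^2}\leq e^{2\sqrt N}.
\]
Together with $r\leq\sqrt N$ this gives the required bound.
\end{proof}

\paragraph{Lemma 4.3.2.}
{\it $\gamma(\Phi_a)\geq\log|\Theta(a,\sigma)|$ for all real $a$.}

\begin{proof}
Take $Y=Y'=(\lambda,\lambda)$. Let $\xi$, $\eta$ run over the numbers $P+\frac12$, with the sign
$\epsilon=1$, and $-Q-\frac12$, with the sign $\epsilon=-1$, attached to the hooks of $\lambda$.
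Write $\mathsf c(\square)$ and $\mathsf h(\square)$ for the content and the hook length of a box.
We use the standard identity
\[
H_\lambda(x):=\prod_{\square\in\lambda}\big(x^2-\mathsf h(\square)^2\big)
=\prod_{\square\in\lambda}\big(x^2-\mathsf c(\square)^2\big)
\prod_{\xi,\eta}(x+\xi-\eta)^{-\epsilon_\xi\epsilon_\eta}.
\]
It compares the two expressions for the tangent weights of the Hilbert scheme of the plane at
$\lambda$, restricted to the antidiagonal torus \cite[Chapter~5]{Nak}.

Write the determinant in \eqref{cauchy} as a product. The factors of \eqref{cauchy} that involve
$a$ then combine to $\pm\prod_{i,j}H_\lambda(a+\sigma_i-\sigma_j)$. At $a=0$ the form
$\Phi_a\otimes E_a$ is the scalar product. Hence
\[
\big(s_Y,(\Phi_a\otimes E_a)s_Y\big)=\prod_{\square\in\lambda}\rho(\mathsf h(\square)),\qquad
\rho(k)=\prod_{i,j=1}^2\frac{k^2-(a+\sigma_i-\sigma_j)^2}{k^2-(\sigma_i-\sigma_j)^2}.
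\]

Let $\lambda=(\ell,\ell-1,\dots,1)$, so that the level is $N=\ell(\ell+1)$. The hook length $2k-1$
occurs $\ell+1-k$ times, and the matrix coefficient equals
$T_\ell=\prod_{l=1}^\ell\prod_{k=1}^l\rho(2k-1)$. By the product formula for the cosine,
\[
\prod_{k\geq1}\rho(2k-1)=\cos^2\frac{\pi a}2\cdot
\frac{\cos\pi(a/2+\sigma)\cos\pi(a/2-\sigma)}{\cos^2\pi\sigma}=\Theta(a,\sigma).
\]
We may assume that this is non-zero. Then $N^{-1/2}\log|T_\ell|\to\log|\Theta(a,\sigma)|$.

In levels $\leq N$ only the oscillators $b^+_{\pm n}$ with $n\leq N$ contribute to $E_a$. After
this truncation $E_a$ is a unitary Weyl operator multiplied by $\exp(a^2\sum_{n\leq N}1/n)$. So
$\|E_a\|_N\leq(eN)^{a^2}$. Decomposing $s_Y$ according to the levels of the two tensor factors, we
get
\[
|T_\ell|\leq(N+1)^2(eN)^{a^2}\|\Phi_a\|_N,
\]
and the lemma follows.
\end{proof}

\paragraph{4.4. Proof of Proposition 4.1.1.}
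For homogeneous $v\in V_\BR$, let $\|v\|_N$ and $\gamma(v)$ refer to the form $(x,Y(v,1)y)$ on
$M$. Let $\gamma_D$ be the supremum of $\gamma(v)$ over $\wt v\leq D$. We write $\lesssim$ for an
inequality up to a factor that is polynomial in $N$; the polynomial may depend on the vectors of
$V$ involved. Recall the estimate \cite{GW}
\[
\|L_kx\|\leq C(1+|k|)^{3/2}(1+\wt x)\|x\|.
\]

The field of $L_{-1}v$ is $\partial Y(v,z)$. For $k\geq2$ the field of $L_{-k}v$ is a normally
ordered product of $Y(v,z)$ with a derivative of the Virasoro field. Moving the Virasoro modes
onto $x$ and $y$, we find that $\|L_{-k}v\|_N\lesssim\|v\|_{N+1}$ for all $k>0$. Thus $\gamma_D$
is the supremum of $\gamma(u)$ over primary $u$ of weight $\leq D$. By \eqref{compress} and
Lemma~4.3.1,
\begin{equation}\label{apriori}
\gamma_D\leq C(1+\sqrt D).
\end{equation}

Clearly $\gamma(\vac)=0$. Let $u\in V_\BR$ be primary of weight $\Delta\geq1$, and let $x,y\in M$
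be homogeneous unit vectors of levels $\leq N$. Put $n=\wt y-\wt x$ and $m=\sigma^2+N+1$. Then
$u_mx=u_my=0$, since $V$ has no vectors of negative weight.

By \eqref{prim}, $[L_{n-m},u_m]$ is $u_n$ multiplied by a negative integer. Hence
\[
|(x,u_ny)|\leq|(x,u_mL_{n-m}y)|\leq\|u_{-m}x\|\,\|L_{n-m}y\|\lesssim\|u_{-m}x\|.
\]
By \eqref{comm},
\[
\|u_{-m}x\|^2=|(x,[u_m,u_{-m}]x)|\leq\sum_{j=0}^{2\Delta-1}\binom{m+\Delta-1}j\|u_{(j)}u\|_N.
\]
The vectors $u_{(j)}u$ have weights less than $2\Delta$. Therefore
$2\gamma(u)\leq\gamma_{2\Delta}$, and so $\gamma_D\leq\frac12\gamma_{2D}$. Iterating and using
\eqref{apriori}, we get
\[
\gamma_D\leq2^{-k}C\big(1+\sqrt{2^kD}\big)\qquad\text{for all }k.
\]
Hence $\gamma_D=0$ for every $D$.

In particular, $\gamma(U)=0$. Since $(W,U_0W)\neq0$, \eqref{compress} gives $\gamma(\Phi_a)=0$,
and Lemma~4.3.2 gives $|\Theta(a,\sigma)|\leq1$. \hfill$\square$

\section{Classification}

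\paragraph{5.1. Set-up.}
The notation is that of Examples~2.3 and~2.4.

\paragraph{Theorem 5.1.1.}
{\it Let $V$ be a unitary vertex operator algebra of central charge $1$.
\begin{enumerate}\itemsep=0pt
\item[$(a)$] If $V$ has a primary vector whose weight is not a perfect square, then it has a
primary vector of weight $4$.
\item[$(b)$] $V$ is isomorphic to $V_{\BZ\alpha}$ or $V_{\BZ\alpha}^+$ with
$\alpha^2\in2\BZ_{>0}$, or to $V_{A_1}^G$ for a closed subgroup $G\subset SO(3)$.
\end{enumerate}}

\paragraph{5.2. Proof.}

\paragraph{5.2.1. Beginning of the proof: a primary vector of weight 4.}
We need one fact from number theory. If $\xi(x)=\sum\alpha_jx^{\theta_j}$ has non-zero real
coefficients and distinct positive exponents, not all integral, then the values of $\xi$ at the
primes are uniformly distributed modulo $1$ \cite{BKMST}. Apply this to $k\sqrt x+jx/q$, where
$k\neq0$ and $j$ are integers. By Weyl's criterion, $\sqrt p$ is uniformly distributed modulo $1$
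as $p$ runs over the primes in any reduced residue class modulo $q$.

If $h$ is not a perfect square, there is a reduced class modulo $4h$ such that $h$ is not a square
modulo any prime of this class. Since $\sqrt{p+1}-\sqrt p\to0$, there are infinitely many primes
$p$ such that
\begin{equation}\label{primes}
h\text{ is not a square modulo }p,\qquad\big|\cos\pi\sqrt{p+1}\big|\leq\tfrac14.
\end{equation}

Suppose now that $V$ has a primary vector of non-square weight and none of weight $4$. By
Proposition~3.1.1 and \eqref{primes}, there is a primary $W\in V_\BR$ of weight $\sigma^2$ with
$|\cos\pi\sigma|\leq1/4$. In particular, $\sigma\notin\BZ$. The same argument applied to $W$ gives
a primary $U\in V_\BR$ of weight $a^2$ with $|\cos\pi a|\leq1/4$ and $(W,U_0W)\neq0$.

Both $\cos^2(\pi a/2)$ and $\sin^2(\pi a/2)$ are then at least $3/8$. By \eqref{Theta},
\[
|\Theta(a,\sigma)|\geq\tfrac38\big(16\cdot\tfrac38-1\big)>1.
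\]
This contradicts Proposition~4.1.1 and proves item $(a)$.

\paragraph{5.2.2. Square weights.}
Let $V^{\rm sq}=\oplus_jH_j\otimes L(j^2)$ be the sum of the Virasoro submodules of $V$ with square
lowest weight. Here $H_j$ is the multiplicity space, and $H_0=\BC$. We use two known results.

\begin{itemize}\itemsep=0pt
\item For integers $i,j,n\geq0$, the space of intertwining operators from $L(i^2)\otimes L(j^2)$
to $L(n)$ is one dimensional if $n=k^2$ with $k\in\BZ$ and $|i-j|\leq k\leq i+j$, and is zero
otherwise \cite{Mil,DJ}. In particular, $V^{\rm sq}$ is a unitary subalgebra of $V$.

\item A simple vertex operator algebra is non-degenerate \cite{Li}. In particular, for each $n$
the map $u^1\otimes\cdots\otimes u^n\mapsto Y(u^1,z_1)\cdots Y(u^n,z_n)\vac$ is injective.
\end{itemize}

\noindent{\bf Lemma.} {\it $V^{\rm sq}\cong V_{A_1}^G$ for a closed subgroup $G\subset SO(3)$.}

\begin{proof}
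Put $A=\oplus_jH_j\otimes R_j$. By \eqref{DG}, $V^{\rm sq}=(A\otimes V_{A_1})^K$ as a Virasoro
module. For $|i-j|\leq k\leq i+j$, the $(i,j,k)$ component of the vertex operator of $V_{A_1}$ is
the tensor product of a Clebsch--Gordan map $R_i\otimes R_j\to R_k$ and an intertwining operator
$\CY_{ij}^k$. By non-degeneracy, $\CY_{ij}^k\neq0$. The corresponding component for $V^{\rm sq}$
is therefore $\mu_{ij}^k\otimes\CY_{ij}^k$ for a unique map $\mu_{ij}^k:H_i\otimes H_j\to H_k$.

Tensoring the maps $\mu_{ij}^k$ with suitably normalized Clebsch--Gordan maps, we obtain a
$K$-equivariant unital product on $A$ such that the vertex operator of $V^{\rm sq}$ is the
restriction of
\[
Y(x\otimes u,z)(y\otimes v)=xy\otimes Y(u,z)v.
\]
Take three invariants $\sum x_r\otimes u^r$, $\sum y_s\otimes v^s$, $\sum t_l\otimes w^l$, where
each of the families $u^r$, $v^s$, $w^l$ is linearly independent. Locality in $V^{\rm sq}$ and in
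$V_{A_1}$ gives
\[
\sum_{r,s,l}\big(x_r(y_st_l)-y_s(x_rt_l)\big)\otimes Y(u^r,z_1)Y(v^s,z_2)Y(w^l,z_3)\vac=0.
\]
By non-degeneracy, $x(yt)=y(xt)$ in $A$. As $A$ is unital, it is commutative and associative. It
has no non-zero proper $K$-stable ideal $I$, because $(I\otimes V_{A_1})^K$ would be a non-zero
proper ideal of the simple algebra $V^{\rm sq}$.

Since $A$ has countable dimension, it admits a homomorphism to $\BC$. The associated equivariant
map $A\to\BC[K]$ is injective. Let $H\subset K$ be the group of right translations that fix $A$
pointwise, and choose a finitely generated $K$-stable subalgebra $B\subset A$ with the same group
$H$. Then $K/H$ is an open orbit in $\operatorname{Spec}B$.

The ideal of its complement is non-zero and $K$-stable, so finitely many of its elements $f_i$
generate the unit ideal of $A$. The open sets $\{f_i\neq0\}\subset K/H$ are affine, with
coordinate rings $B_{f_i}=A_{f_i}$. Hence $K/H$ is affine and $A=\BC[K/H]$. By Matsushima's theorem
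\cite{Mat}, $H$ is reductive. After a conjugation it is the complexification of a closed subgroup
$G\subset SO(3)$, and $V^{\rm sq}=V_{A_1}^H=V_{A_1}^G$.
\end{proof}

\paragraph{5.2.3. Extensions of $\boldsymbol{\pi_0}$ and $\boldsymbol{\pi_0^+}$.}\quad

\medskip

\noindent{\bf Lemma.} {\it
\begin{enumerate}\itemsep=0pt
\item[$(i)$] If $V_1\neq0$, then $V$ is isomorphic to $\pi_0$ or to some $V_{\BZ\alpha}$.
\item[$(ii)$] If $V_1=0$ and $V$ contains $\pi_0^+$ as a unitary subalgebra with the same
conformal vector, then $V$ is isomorphic to $\pi_0^+$ or to some $V_{\BZ\alpha}^+$.
\end{enumerate}}

\begin{proof}
Let $\CY$ be the Heisenberg intertwining operator from $\pi_\lambda\otimes\pi_\mu$ to
$\pi_{\lambda+\mu}$, normalized by $\CY(e^\lambda,z)e^\mu=z^{\lambda\mu}(e^{\lambda+\mu}+\cdots)$.
For a graded algebra $A=\oplus_{\lambda\in\BR}A_\lambda$, not assumed associative, put
\[
V(A)=\bigoplus_\lambda A_\lambda\otimes\pi_\lambda,\qquad
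Y(x\otimes u,z)(y\otimes v)=xy\otimes\CY(u,z)v.
\]

In case $(i)$, a unit vector of $(V_\BR)_1$ multiplied by $\sqrt{-1}$ is a Heisenberg current $b$
such that $b_0$ is diagonalizable with real eigenvalues. The real vector
$L_{-2}\vac-\frac12b_{-1}^2\vac$ has square norm $(c-1)/2=0$, so $\pi_0\subset V$ has the same
conformal vector. Intertwining operators between Fock modules are multiples of $\CY$. Hence
$V=V(A)$ for some $A$.

In case $(ii)$, $V$ is a direct sum of simple $\pi_0^+$-modules. By \cite{DN} the simple modules
are $\pi_0^\pm$, the modules $\pi_\lambda\cong\pi_{-\lambda}$ with $\lambda\neq0$, and two modules
of lowest weights $1/16$ and $9/16$. Since weights are integral and $V_1=0$,
\[
V=\pi_0^+\oplus\bigoplus_{\lambda>0}A_\lambda\otimes\pi_\lambda
\]
for some multiplicity spaces $A_\lambda$. By \cite{Abe}, for $\lambda,\mu,\nu>0$ the space of
intertwining operators from $\pi_\lambda\otimes\pi_\mu$ to $\pi_\nu$ is one dimensional if
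$\nu=|\lambda\pm\mu|$ and zero otherwise. For the target $\pi_0^+$ it is one dimensional if
$\lambda=\mu$ and zero otherwise. So all these operators come from $\CY$.

Put $A_0=\BC$ and $A_{-\lambda}=A_\lambda$, and let $\theta$ interchange $A_{\pm\lambda}$. It
follows that $V=V(A)^\theta$ for a unique $\theta$-invariant product on $A$.

In both cases $A$ is unital, $A_0=\BC$, and $A_\lambda=0$ unless $\lambda^2\in2\BZ$. The product
$A_\lambda\otimes A_{-\lambda}\to\BC$ is non-degenerate, being proportional to the invariant form.
We claim that for $x\in A_\lambda$, $y\in A_\mu$, $t\in A_\nu$,
\begin{equation}\label{braid}
x(yt)=(-1)^{\lambda\mu}y(xt)\ \text{ if }\lambda\mu\in\BZ,\qquad
x(yt)=y(xt)=0\ \text{ otherwise.}
\end{equation}
Indeed,
\[
\CY(e^\lambda,z_1)\CY(e^\mu,z_2)e^\nu=(z_1-z_2)^{\lambda\mu}z_1^{\lambda\nu}z_2^{\mu\nu}
\exp\Big(\sum_{n>0}\frac{\lambda z_1^n+\mu z_2^n}n\,b_{-n}\Big)e^{\lambda+\mu+\nu}.
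\]
Write out locality for $x\otimes e^\lambda$ and $y\otimes e^\mu$ acting on $t\otimes e^\nu$. In
case $(ii)$ use the $\theta$-symmetrizations of these vectors, and take the component of charge
$\lambda+\mu+\nu$. The terms with different signs of $\lambda$, $\mu$ can be separated by a
polynomial in $b_1$, $z_1$, $z_2$, because $b_1$ acts on the above series by $\lambda z_1+\mu z_2$.
In both cases we find that
\[
x(yt)\,(z_1-z_2)^{\lambda\mu}-y(xt)\,(z_2-z_1)^{\lambda\mu}
\]
is killed by a non-zero polynomial in $z_1$, $z_2$, each binomial being expanded in its second
variable. If $\lambda\mu\notin\BZ$, the two terms involve different cosets of exponents of $z_1$
and vanish separately. If $\lambda\mu\in\BZ$, we multiply by a high power of $z_1-z_2$ and compare
coefficients. This proves \eqref{braid}.

Let $x\in A_\lambda$ and $y\in A_\mu$ be non-zero, and choose $x'\in A_{-\lambda}$ with $xx'=1$.
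Since $y(xx')=y\neq0$, \eqref{braid} gives $\lambda\mu\in\BZ$ and $y=\pm x(yx')$. Thus
$A_{\mu-\lambda}\neq0$, and taking $\mu=\lambda$ we see that $\dim A_\lambda=1$. So the support of
$A$ is a subgroup of $\BR$ whose elements have even squares. It is $0$ or $\BZ\alpha$ with
$\alpha^2\in2\BZ_{>0}$.

All the products $\lambda\mu$ are then even. By \eqref{braid}, $A$ is commutative and associative,
so it is the group algebra of its support, and $V(A)$ is $\pi_0$ or $V_{\BZ\alpha}$. In case
$(ii)$ we scale the generator $x\in A_\alpha$ so that $x\,\theta(x)=1$. Then $\theta$ becomes the
involution of Example~2.3.
\end{proof}

\paragraph{5.2.4. Conclusion of the proof.}
If $V=V^{\rm sq}$, then item $(b)$ is the lemma of Section~5.2.2. Otherwise, by item $(a)$,
$V^{\rm sq}\cong V_{A_1}^G$ has a primary vector of weight $4$. By \eqref{DG} this means that
$R_2^G\neq0$, so $G$ fixes a non-zero traceless real symmetric $3\times3$ matrix. Such a matrix
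has a simple eigenvalue. Hence $G$ preserves a line and, up to conjugation, lies in $O(2)$.

Any two unitary structures on a simple vertex operator algebra differ by an automorphism
\cite[Chapter~5]{CKLW}. We may therefore take the isomorphism $V^{\rm sq}\cong V_{A_1}^G$ to be
unitary. Then $\pi_0^+=V_{A_1}^{O(2)}$ is a unitary subalgebra of $V$, and the lemma of
Section~5.2.3 completes the proof of Theorem~5.1.1. \hfill$\square$

\paragraph{Corollary 5.2.5.}
{\it Every unitary vertex operator algebra of central charge $1$ is energy bounded and strongly
local, and so generates a conformal net.}

\begin{proof}
By Theorem~5.1.1 it is a unitary subalgebra of a rank one lattice algebra. These lattice algebras
and their unitary subalgebras are energy bounded and strongly local
\cite[Chapters~7 and~8]{CKLW}.
\end{proof}

\section{Conformal net interpretation}

\paragraph{6.1. The spectrum condition.}
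Let $\CA$ be an irreducible diffeomorphism covariant conformal net on the circle with $c=1$. It
satisfies the spectrum condition if either it is the Virasoro net or its vacuum Hilbert space
contains $L(j^2)$ for some integer $j\geq1$. Xu \cite{Xu} proved that such a net is isomorphic to
the net of one of the algebras in Theorem~5.1.1$(b)$.

Suppose that the eigenspaces of $L_0$ in the vacuum Hilbert space are finite dimensional.
Henriques and Tener \cite{HT} have shown that the finite energy vectors then form a unitary vertex
operator algebra with the same action of the Virasoro algebra. Their theorem is used only in the
following statement.

\paragraph{Corollary 6.2.}
{\it Every conformal net of central charge $1$ with finite dimensional eigenspaces of $L_0$
satisfies the spectrum condition. It is therefore isomorphic to the net of $V_{\BZ\alpha}$,
$V_{\BZ\alpha}^+$ or $V_{A_1}^G$.}

\begin{proof}
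If $\CA$ is not the Virasoro net, then its vertex operator algebra has a primary vector of
positive weight. Either this weight is a perfect square, or Theorem~5.1.1$(a)$ provides a primary
vector of weight $4$.
\end{proof}

\begin{thebibliography}{99}
\footnotesize\itemsep=0pt

\bibitem{Abe} Abe T., Fusion rules for the free bosonic orbifold vertex operator algebra,
{\it J. Algebra} {\bf 229} (2000), 333--374.

\bibitem{AFLT} Alba V.A., Fateev V.A., Litvinov A.V., Tarnopolsky G.M., On combinatorial expansion
of the conformal blocks arising from AGT conjecture, {\it Lett. Math. Phys.} {\bf 98} (2011),
33--64.

\bibitem{BB} Belavin A., Belavin V., AGT conjecture and integrable structure of conformal field
theory for $c=1$, {\it Nuclear Phys.~B} {\bf 850} (2011), 199--213.

\bibitem{BKMST} Bergelson V., Kolesnik G., Madritsch M., Son Y., Tichy R., Uniform distribution of
prime powers and sets of recurrence and van der Corput sets in $\BZ^k$, {\it Israel J. Math.}
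{\bf 201} (2014), 729--760.

\bibitem{Car} Carpi S., On the representation theory of Virasoro nets, {\it Comm. Math. Phys.}
{\bf 244} (2004), 261--284.

\bibitem{CGH} Carpi S., Gaudio T., Hillier R., Classification of unitary vertex subalgebras and
conformal subnets for rank-one lattice chiral CFT models, {\it J. Math. Phys.} {\bf 60} (2019),
093505.

\bibitem{CKLW} Carpi S., Kawahigashi Y., Longo R., Weiner M., From vertex operator algebras to
conformal nets and back, {\it Mem. Amer. Math. Soc.} {\bf 254} (2018), no.~1213.

\bibitem{CTW} Carpi S., Tanimoto Y., Weiner M., Local energy bounds and strong locality in chiral
CFT, {\it Comm. Math. Phys.} {\bf 390} (2022), 169--192.

\bibitem{DG} Dong C., Griess R.L., Rank one lattice type vertex operator algebras and their
automorphism groups, {\it J.~Algebra} {\bf 208} (1998), 262--275.

\bibitem{DJ} Dong C., Jiang C., A characterization of vertex operator algebra
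$L(\frac12,0)\otimes L(\frac12,0)$, {\it Comm. Math. Phys.} {\bf 296} (2010), 69--88.

\bibitem{DN} Dong C., Nagatomo K., Classification of irreducible modules for the vertex operator
algebra $M(1)^+$, {\it J.~Algebra} {\bf 216} (1999), 384--404.

\bibitem{GR} Gannon T., Rayhaun B.C., Classification of rational $c=1$ vertex operator algebras
and vertex operator superalgebras, arXiv:2609.00122.

\bibitem{GM} Gavrylenko P., Marshakov A., Free fermions, $W$-algebras, and isomonodromic
deformations, {\it Theoret. and Math. Phys.} {\bf 187} (2016), 649--677.

\bibitem{Gin} Ginsparg P., Curiosities at $c=1$, {\it Nuclear Phys.~B} {\bf 295} (1988), 153--170.

\bibitem{GW} Goodman R., Wallach N.R., Projective unitary positive-energy representations of
${\rm Diff}(S^1)$, {\it J. Funct. Anal.} {\bf 63} (1985), 299--321.

\bibitem{HT} Henriques A.G., Tener J.E., Every conformal net has an associated unitary VOA,
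preprint, 2025.

\bibitem{KR} Kac V.G., Raina A.K., Bombay lectures on highest weight representations of infinite
dimensional Lie algebras, World Scientific, Singapore, 1987.

\bibitem{KL} Kawahigashi Y., Longo R., Classification of local conformal nets. Case $c<1$,
{\it Ann. of Math.} {\bf 160} (2004), 493--522.

\bibitem{Kir} Kiritsis E., Proof of the completeness of the classification of rational conformal
theories with $c=1$, {\it Phys. Lett.~B} {\bf 217} (1989), 427--430.

\bibitem{Li} Li H., Simple vertex operator algebras are nondegenerate, {\it J. Algebra} {\bf 267}
(2003), 199--211.

\bibitem{Mat} Matsushima Y., Espaces homog\`enes de Stein des groupes de Lie complexes,
{\it Nagoya Math.~J.} {\bf 16} (1960), 205--218.

\bibitem{McR} McRae R., On the tensor structure of modules for compact orbifold vertex operator
algebras, {\it Math.~Z.} {\bf 296} (2020), 409--452.

\bibitem{Mil} Milas A., Fusion rings for degenerate minimal models, {\it J. Algebra} {\bf 254}
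(2002), 300--335.

\bibitem{Nak} Nakajima H., Lectures on Hilbert schemes of points on surfaces, {\it University
Lecture Series}, Vol.~18, American Mathematical Society, Providence, RI, 1999.

\bibitem{Wang} Wang W., Rationality of Virasoro vertex operator algebras, {\it Int. Math. Res.
Not.} {\bf 1993} (1993), no.~7, 197--211.

\bibitem{Xu} Xu F., Strong additivity and conformal nets, {\it Pacific J. Math.} {\bf 221} (2005),
167--199.

\end{thebibliography}
\end{document}
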